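# Inconsistent solutions and the approximation of positive closed currents by algebraic cycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1982 Demailly asked whether strongly positive closed currents are weak limits of effective cycles. We answer this question in every bidimension $(p,p)$ for $\mathbb P^n$, for $\mathbb C^n$ and for all rational homogeneous manifolds of dimension $n$. The answer is affirmative exactly when $p\in\{0,1,n-1,n\}$. The case $p=1$ is proved with a variant of the *inconsistent solutions* of Daemi and Fukaya. For $2\le p\le n-2$ we find a local obstruction, which gives counterexamples on every Kähler manifold.

## 1. Introduction

Positive closed currents are the analytic counterparts of effective cycles. This paper is concerned with the question of whether they are all limits of effective cycles.

More precisely, let $X$ be a complex manifold of dimension $n$. Write $\mathcal P_p(X)$ for the cone of strongly positive closed currents of bidimension $(p,p)$, with its weak topology, which is metrizable. An *effective $p$-cycle* is a finite sum $\sum c_i[V_i]$, where $c_i>0$ and each $V_i$ is a closed analytic subset of pure dimension $p$. Let $\mathcal C_p(X)\subset\mathcal P_p(X)$ be the closure of the set of effective $p$-cycles.

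Demailly [De] asked whether, for $X$ projective or Stein, the only obstruction to membership in $\mathcal C_p(X)$ is cohomological. For projective $X$, the condition is that the class of the current lie in the real span of the integral Hodge classes. He proved the statement for $p=n-1$, and showed that in general it implies the Hodge conjecture. On the following manifolds the cohomological condition is vacuous.

**Theorem 1.** *Let $X$ be $\mathbb C^n$ or a rational homogeneous manifold of dimension $n$, for example $\mathbb P^n$. Then $\mathcal C_p(X)=\mathcal P_p(X)$ if and only if $p\in\{0,1,n-1,n\}$.*

The new content of Theorem 1 lies in the next two results.

**Theorem 2.** *On a rational homogeneous manifold, every positive closed current of bidimension $(1,1)$ is a weak limit of positive linear combinations of algebraic curves.*

**Theorem 3.** *Let $(X,\omega)$ be a Kähler manifold of dimension $n$, compact or not, and let $2\le p\le n-2$. There is a smooth strongly positive closed form which is cohomologous to $\omega^{n-p}$ and does not belong to $\mathcal C_p(X)$.*

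Taking $\omega$ integral or exact, we see that Demailly's question has a negative answer in these bidimensions on every projective manifold and every Stein manifold.

The difficulty in Theorem 2 is the following. Geometric measure theory approximates the current by closed surfaces which are almost holomorphic, but it gives no bound on their genus. The space of curves of degree $d$ and genus $g$ in $\mathbb P^n$ has expected dimension $(n+1)d+(n-3)(1-g)$. So one cannot expect to perturb these surfaces into holomorphic curves.

Daemi and Fukaya [DF] met an overdetermined gluing problem in Lagrangian Floer theory. They dealt with it by introducing *inconsistent solutions*, in which the pieces of a curve agree on each neck only up to the action of $\mathbb C_*$. Such objects are easy to construct, and the obstruction is isolated in a separate consistency equation. We use the same two steps, with a transitive group $G$ in place of $\mathbb C_*$. Our consistency equation asks that a holomorphic $G$-bundle on the surface be trivial. We solve it meromorphically on ramified covers. The loss of degree is controlled by the size of the inconsistency alone, independently of the genus.

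**Remark 1.1.** Babaee and Huh [BH] gave the first counterexample to Demailly's statement, on a toric fourfold. Adiprasito and Babaee [AB] gave toric examples in every dimension and codimension greater than one. The argument of [BH] applies the Hodge index theorem to the cohomology class of an extremal current, so it gives no information on $\mathbb P^n$. Positive results in higher codimension were known for products of $(1,1)$-currents; see [CM]. To our knowledge, the question was open on $\mathbb P^n$ and on $\mathbb C^n$ for all $1\le p\le n-2$.

Our example for Theorem 3 is a tropical current, of the kind studied in [La, BH]. The idea of testing such a current against the Hodge index theorem comes from [BH]. We make that test local with an integration by parts familiar from the study of harmonic functions on Kähler manifolds [Li]. The equation in Definition 3.1 is the gauged Cauchy–Riemann equation of [CGS]. Proposition 3.3 is related to Miyaoka's numerical criterion for semistability [Mi].

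We do not settle the case $p=1$ on general projective or Stein manifolds.

**Outline of Contents.** Section 2 describes an example which motivates the construction. In Section 3 we define inconsistent solutions and state two results about them. Theorem 2 is deduced from these results in Section 4, and they are proved in Section 5. The local obstruction is the subject of Section 6. Theorems 1 and 3 are proved in Section 7.

## 2. A Special Case

Fix $0<|q|<1$ and $\rho\ne1$ with $|\rho|=1$. Put
$$\theta(z)=\prod_{k\ge0}(1-q^kz)(1-q^{k+1}/z),\qquad u(z)=\theta(z)/\theta(\rho z).$$
Then $u:\mathbb C_*\to\mathbb P^1$ satisfies $u(qz)=\rho\,u(z)$. Thus $u$ is a holomorphic map on the torus $\Sigma=\mathbb C_*/q^{\mathbb Z}$ cut along a neck, and the two sides match up to the action of $\rho$. This is an inconsistency of the kind considered in [DF].

The map has one pole on $\Sigma$. It cannot be corrected on $\Sigma$, because a torus has no holomorphic map of degree one to $\mathbb P^1$. However, if $\rho^N=1$, then $u$ is an honest map of degree $N$ on an $N$-fold cover of $\Sigma$. Consistency is restored, and the degree per sheet is unchanged.

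In this example the values of $u$ over a point of $\Sigma$ spread along a circle. To approximate a given current, we need most of the values to stay close together. This is the reason for using ramified covers below.

## 3. Inconsistent Solutions and the Main Analytical Results

In Sections 3–5, $X$ is rational homogeneous. We fix an embedding $X\subset\mathbb P(V)$ and a connected algebraic subgroup $G\subset GL(V)$ acting transitively on $X$. Let $\omega$ be the Fubini–Study form for which lines have area one. The infinitesimal action of $\xi\in\mathfrak g$ at $x\in X$ is written $\xi\cdot x$. We put $dd^c=\frac{i}{2\pi}\partial\bar\partial$.

A *surface* $(\Sigma,j)$ is a closed Riemann surface, possibly disconnected. We write $\|\cdot\|$ for the $L^2$ norm of 1-forms and $\|\cdot\|_1$ for the $L^1$ norm of 2-forms. Both are conformally invariant. For a smooth map $f:\Sigma\to X$, let $\bar\partial f=\frac12(df+J\,df\,j)$. We have the energy identity
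$$\tfrac12\|df\|^2=\int_\Sigma f^*\omega+\|\bar\partial f\|^2.\tag{3.1}$$

**Definition 3.1.** An *inconsistent solution* is a triple $(\Sigma,f,A)$, where $f:\Sigma\to X$ is a smooth map and $A$ is a smooth $\mathfrak g$-valued $(0,1)$-form such that
$$\bar\partial f+A\cdot f=0.$$
Its *defect* is $\mathfrak d(A)=\|A\|^2+\|dA\|_1$.

Near every point of $\Sigma$ there is a smooth $G$-valued function $g$ with $g^{-1}\bar\partial g=A$ [KM]. We call it a *local frame*. For any local frame, $u=g\cdot f$ is holomorphic. Two local frames satisfy $g_1=g_{12}g_2$ with $g_{12}$ holomorphic, and then $u_1=g_{12}\cdot u_2$. So an inconsistent solution consists of holomorphic pieces which agree on overlaps up to the action of $G$.

**Proposition 3.2.** *For any $T\in\mathcal P_1(X)$, there are inconsistent solutions $(\Sigma_k,f_k,A_k)$ and numbers $\lambda_k>0$ such that*
$$\lambda_k(f_k)_*[\Sigma_k]\to T,\qquad \sup_k\lambda_k\|df_k\|^2<\infty,\qquad \lambda_k\mathfrak d(A_k)\to0.$$

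The group $G$ acts by right multiplication on its closure in $\mathbb P(\operatorname{End}V\oplus\mathbb C)$. Let $F$ be an equivariant projective resolution of this closure which is an isomorphism over $G$ [Ko]. If $X=\mathbb P(V)$, one may take $G=GL(V)$ and $F=\mathbb P(\operatorname{End}V\oplus\mathbb C)$.

Let $\nu$ be a smooth positive volume form on $F$ of total mass one. For a compact set $N\subset G$ and a form $\phi$ on $X$, define
$$\phi_N=\int_N b^*\phi\;d\nu(b).$$

**Proposition 3.3.** *For any inconsistent solution $(\Sigma,f,A)$ and any $\eta>0$, there is $S\in\mathcal C_1(X)$ with the following properties.*

1. $\langle S,\omega\rangle\le\int_\Sigma f^*\omega+C_1\mathfrak d(A)+\eta$.
2. *For every compact $N\subset G$ and every smooth semipositive $(1,1)$-form $\phi$,*
$$\langle S,\phi\rangle\ge\int_\Sigma f^*\phi_N-C_2\|A\|\,\|df\|.$$

*Here $C_1$ depends on $\nu$, and $C_2$ depends on $\nu$, $N$ and $\phi$. Neither depends on $(\Sigma,f,A)$ or $\eta$.*

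## 4. Approximation by Curves

We deduce Theorem 2 from the two propositions. Let $T\in\mathcal P_1(X)$. Fix $\varepsilon>0$ and a compact neighborhood $N$ of $1\in G$, and choose $\nu$ with $\nu(N)\ge1-\varepsilon$. Take the inconsistent solutions of Proposition 3.2. Applying Proposition 3.3 with $\eta=1/(k\lambda_k)$ gives currents $S_k\in\mathcal C_1(X)$.

By property (1), a subsequence of $\lambda_kS_k$ converges to some $S\in\mathcal C_1(X)$ with
$$\langle S,\omega\rangle\le\langle T,\omega\rangle.$$
Define $T_N$ by $\langle T_N,\phi\rangle=\langle T,\phi_N\rangle$. Since $\lambda_k\|A_k\|\,\|df_k\|\to0$, property (2) shows that $S-T_N$ is a positive current.

Each $b^*\omega$ is cohomologous to $\omega$, so $\langle T_N,\omega\rangle=\nu(N)\langle T,\omega\rangle$. Therefore $S-T_N$ has mass at most $\varepsilon\langle T,\omega\rangle$.

Now let $N$ shrink to $\{1\}$ and let $\varepsilon\to0$. Then $\phi_N\to\phi$ uniformly for every smooth $\phi$, so $T_N\to T$. Hence the corresponding currents $S$ converge to $T$, and $T\in\mathcal C_1(X)$. ∎

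## 5. Proof of the Main Analytical Results

Fix an isometric embedding $X\subset\mathbb R^M$. Let $\Pi$ be the nearest point projection from a tubular neighborhood onto $X$.

### 5.1. Approximate Solutions

We use two facts about real currents with compact support in $\mathbb R^M$.

(a) Let $T$ be normal and $\varepsilon>0$. Then $T=P+R+\partial Q$, where $P$ is polyhedral, $\mathbf M(P)\le\mathbf M(T)+\varepsilon$ and $\mathbf M(R)+\mathbf M(Q)\le\varepsilon$. All supports may be taken within $\varepsilon$ of the support of $T$ [Fe, 4.1.12, 4.1.23].

(b) Let $R$ be normal with polyhedral boundary, and let $\varepsilon>0$. There is a polyhedral chain $R'$, supported within $\varepsilon$ of the support of $R$, with $\partial R'=\partial R$ and $\mathbf M(R')\le C\,\mathbf M(R)+\varepsilon$. Here $C$ is a dimensional constant. This is the deformation theorem [Fe, 4.2.9], applied with a sufficiently fine grid.

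**Lemma 5.1.** *For $T\in\mathcal P_1(X)$, there are smooth maps $f_k:\Sigma_k\to X$ and numbers $\lambda_k>0$ such that $\lambda_k(f_k)_*[\Sigma_k]\to T$, the sequence $\lambda_k\|df_k\|^2$ is bounded, and $\lambda_k\|\bar\partial f_k\|^2\to0$.*

*Proof.* Regard $T$ as a closed 2-current in $\mathbb R^M$. Positivity gives $\mathbf M(T)=\langle T,\omega\rangle$. Apply (a). Since $\partial R=-\partial P$, we can then apply (b). The chain $Z=P+R'$ is a polyhedral cycle within $2\varepsilon$ of $X$, of mass at most $\langle T,\omega\rangle+O(\varepsilon)$. It tends to $T$ as $\varepsilon\to0$.

Subdivide so that $Z$ is a simplicial cycle. The cycle condition is a rational linear system, so we may assume after a small perturbation that the coefficients are rational. Then $Z=\lambda\sum\Delta_i$, where the $\Delta_i$ are oriented triangles, with repetitions, and $\mathbf M(Z)=\lambda\sum\operatorname{area}(\Delta_i)$.

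Since $\partial Z=0$, the sides of these triangles can be paired so that paired sides coincide with opposite orientations. Gluing along the pairs gives a closed oriented surface $\Sigma$ with a flat cone metric, and hence a complex structure. The tautological map $f_0:\Sigma\to\mathbb R^M$ is continuous and of class $W^{1,2}$, and $\frac{\lambda}{2}\|df_0\|^2=\mathbf M(Z)$.

Approximate $f_0$ in $C^0\cap W^{1,2}$ by a smooth map and compose with $\Pi$, whose derivative has norm $1+O(\varepsilon)$. If the approximation is close enough, the resulting maps $f$ satisfy
$$\lambda f_*[\Sigma]\to T,\qquad \tfrac{\lambda}{2}\|df\|^2\le\langle T,\omega\rangle+O(\varepsilon).$$
By (3.1), $\lambda\|\bar\partial f\|^2\to0$. ∎

### 5.2. A Linear Estimate

The defect involves a derivative of $A$, which Lemma 5.1 does not control. The next lemma supplies this control with constants independent of the surface.

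**Lemma 5.2.** *Let $a$ be a smooth real 1-form on $\Sigma$ and let $\delta>0$. There is a smooth real function $v$ such that*
$$|v|\le\delta,\qquad\|da+d{*}dv\|_1\le\|a\|^2/\delta,\qquad\|dv\|\le2\|a\|.$$

*Proof.* We may assume $a\neq0$. Let $D$ be the infimum of $\|da+d{*}dv\|_1$ over smooth $v$ with $|v|\le\delta$. By the Hahn–Banach theorem, there is a measurable function $\psi$ with $|\psi|\le1$ such that $\int\psi\,(da+d{*}dv)\ge D$ for all such $v$.

Let $\psi_t$ be the heat flow of $\psi$ for some conformal metric. Since $|\psi_t|\le1$, we may take $v=\delta\psi_{2t}$. This gives
$$D\le\int\psi\,da-\delta\|d\psi_t\|^2\le\int(\psi-\psi_t)\,da+\|a\|\,\|d\psi_t\|-\delta\|d\psi_t\|^2.$$
The last two terms sum to at most $\|a\|^2/(4\delta)$. Letting $t\to0$, we obtain $D\le\|a\|^2/(4\delta)$.

Hence there is a $v$ satisfying the first two inequalities. With $e=da+d{*}dv$, we have
$$\|dv\|^2=-\int v\,e+\int v\,da\le\|a\|^2+\|a\|\,\|dv\|,$$
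which implies the third. ∎

### 5.3. Construction of Inconsistent Solutions

**Lemma 5.3.** *There are constants $C,\delta_0>0$ with the following property. Suppose that $f:\Sigma\to X$ is smooth, $\|df\|^2\le E$ and $\|\bar\partial f\|^2\le\delta^2E$, where $0<\delta\le\delta_0$. Then there is an inconsistent solution $(\Sigma,f',A)$ with*
$$|f'-f|\le C\delta,\qquad\|df'-df\|^2\le C\delta^2E,\qquad\mathfrak d(A)\le C\delta E.$$
*The differences are taken in $\mathbb R^M$.*

*Proof.* Let $y_l$ be the coordinates on $\mathbb R^M$. Put $f_l=y_l\circ f$, and define the 1-form $\theta_l=-dy_l\circ J$ on $X$. Since $*df_l=-df_l\circ j$, the form $a_l=*df_l-f^*\theta_l$ equals $2\,dy_l(J\bar\partial f)$. In particular $\|a_l\|^2\le4\delta^2E$.

Apply Lemma 5.2 to each $a_l$ to obtain $v=(v_l)$, and put $w=f+v$. Then
$$d{*}dw_l=f^*d\theta_l+e_l,\qquad\|e_l\|_1\le4\delta E,\qquad\|dv_l\|^2\le16\delta^2E.\tag{5.1}$$
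The map $f'=\Pi\circ w$ satisfies the first two estimates of the lemma.

Since the action is transitive, there is a smooth $\mathfrak g$-valued $(1,0)$-form $\sigma$ on $X$ with $\sigma(\zeta)\cdot x=\zeta$ for all $\zeta\in T_xX$. Put $A=-\sigma(\bar\partial f')$. Then $(\Sigma,f',A)$ is an inconsistent solution. Writing $\Pi^*\sigma=\sum s_l\,dy_l$, we have
$$A=-\tfrac12\sum_l s_l(w)\,(dw_l-i{*}dw_l).\tag{5.2}$$
If $w$ is replaced by $f$, the right hand side becomes $-\sigma(\bar\partial f)$. Hence $|A|\le C(|\bar\partial f|+\delta|df|+|dv|)$, and $\|A\|^2\le C\delta^2E$.

Differentiating (5.2) and using (5.1), we get
$$dA=B(df)+O\Big(\delta|df|^2+|df||dv|+|dv|^2+\sum_l|e_l|\Big),$$
where
$$B(df)=-\tfrac12\sum_l d(s_l\circ f)\wedge(df_l-i{*}df_l)+\tfrac i2\sum_l s_l(f)\,f^*d\theta_l.$$
The expression $B$ is a pointwise quadratic form in $df$, with smooth coefficients on $X$.

For a holomorphic germ $f$ we have $a_l=0$. The same computation with $v=0$ then gives $B(df)=dA=0$. So $B$ vanishes on complex linear maps, and therefore $|B(df)|\le C|df||\bar\partial f|$ for every $f$. By the Cauchy–Schwarz inequality, $\|dA\|_1\le C\delta E$. ∎

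*Proof of Proposition 3.2.* Apply Lemma 5.3 to the maps of Lemma 5.1, with $E=c/\lambda_k$ for a large constant $c$ and with $\delta=\delta_k\to0$. For a smooth 2-form $\phi$, replacing $f_k$ by $f_k'$ changes $\lambda_k\int f_k^*\phi$ by $O(\delta_k)$. ∎

### 5.4. Restoring Consistency

We now prove Proposition 3.3. By summing over components and using the Cauchy–Schwarz inequality, we may assume that $\Sigma$ is connected.

Let $m=\dim F$. Fix an ample line bundle $L$ on $F$ to which the right action of $G$ lifts [MFK, Corollary 1.6], and let $c_0=\int_Fc_1(L)^m$. By Yau's theorem [Ya], $L$ has a Hermitian metric whose curvature $\omega_F$ is a Kähler form with $\omega_F^m=c_0\nu$.

**Step 1 (The twisted product).** Let $Y$ be the smooth manifold $\Sigma\times F$. A local frame $g$ on $U\subset\Sigma$ determines a chart
$$U\times F\to Y,\qquad(z,c)\mapsto(z,c\,g(z)).\tag{5.3}$$
The transition maps are holomorphic, so these charts make $Y$ a compact complex manifold. In the same way, $\Sigma\times L$ becomes a holomorphic line bundle $\mathcal L$ on $Y$.

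On $Y^\circ=\Sigma\times G$ define $\operatorname{ev}(z,b)=b\cdot f(z)$. In the chart (5.3) this map is $(z,c)\mapsto c\cdot u(z)$, where $u=g\cdot f$. Hence it is holomorphic.

**Step 2 (A Kähler form).** Give $\mathcal L$ the metric pulled back from $L$, and let $\Omega_0$ be its curvature. In the chart (5.3),
$$\Omega_0=\omega_F+dd^c\,\Psi(c,g(z)).$$
Here $\Psi$ is a fixed smooth function on $F\times G$, which records the effect of the action on the metric of $L$. It satisfies $\Psi(\cdot,1)=0$.

Fix $z_0\in\Sigma$ and write $A=a\,d\bar z$ near $z_0$. After multiplying $g$ on the left by a holomorphic $G$-valued function, we may assume $g(z_0)=1$ and $g_z(z_0)=0$. The equation $g_{\bar z}=ga$ then gives $g_{\bar z}=a$ and $g_{z\bar z}=a_z$ at $z_0$. Along the fiber over $z_0$, we therefore have
$$\Omega_0=\omega_F+i\,dz\wedge\bar\vartheta+i\,\vartheta\wedge d\bar z+\tau\,i\,dz\wedge d\bar z,\tag{5.4}$$
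where $\vartheta$ is a $(1,0)$-form on $F$ and
$$|\vartheta|\le C|a|,\qquad|\tau|\le C(|a|^2+|a_z|).$$
The constant $C$ depends only on the metric of $L$.

It follows that $\Omega=\Omega_0+\beta$ is a Kähler form whenever $\beta$ is a smooth area form on $\Sigma$ with
$$\beta>C'(|a|^2+|a_z|)\,i\,dz\wedge d\bar z.$$
The right hand side is independent of the coordinate, and its integral is at most $C''\mathfrak d(A)$. Given $\eta'>0$, we choose $\beta$ so that $\int\beta$ is rational and
$$\int_\Sigma\beta\le C''\mathfrak d(A)+\eta'.\tag{5.5}$$
The class of $\Omega$ is rational, so $Y$ is projective.

**Step 3 (The current $S$).** Let $\mathcal E$ be the bundle $\Sigma\times V$ with the holomorphic structure $\bar\partial+A$. The lines $f(z)$ form a holomorphic subbundle $\Lambda\subset\mathcal E$ of degree $-\int f^*\omega$.

The map $F\to\mathbb P(\operatorname{End}V\oplus\mathbb C)$ induces a holomorphic map $Y\to\mathbb P(\operatorname{Hom}(\mathcal E,V)\oplus\mathcal O)$. Let $\mathcal H^{-1}$ be the pullback of the tautological line bundle. Evaluation gives a holomorphic bundle map $\mathcal H^{-1}\otimes\Lambda\to Y\times V$. On $Y^\circ$ this map is nowhere zero and defines $\operatorname{ev}$.

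Thus $\operatorname{ev}$ is a rational map given by sections of $\mathcal H\otimes\Lambda^{-1}$. Choose a projective resolution $\mu:\widetilde Y\to Y$ of its indeterminacy which is an isomorphism over $Y^\circ$. Let $e:\widetilde Y\to X$ be the resulting morphism, and define
$$S=c_0^{-1}\,e_*(\mu^*\Omega^m).$$

By Tian's theorem [Ti], $\Omega$ is the uniform limit of forms $k^{-1}\Phi_k^*\omega_{FS}$, where the $\Phi_k$ are projective embeddings of $Y$. By Crofton's formula, $(\Phi_k\circ\mu)^*\omega_{FS}^m$ is the average of the preimages of linear subspaces of codimension $m$. Almost all of these preimages are algebraic curves in $\widetilde Y$. Pushing forward by $e$, we conclude that $S\in\mathcal C_1(X)$.

**Step 4 (The upper bound).** We have $e^*\mathcal O(1)=\mu^*(\mathcal H\otimes\Lambda^{-1})(-Z)$ with $Z$ effective, and $\int_Z\mu^*\Omega^m\ge0$. On $Y=\Sigma\times F$, the classes $c_1(\mathcal H)$ and $c_1(\mathcal L)$ are pulled back from fixed classes $H$ and $c_1(L)$ on $F$. Hence
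$$\langle S,\omega\rangle\le c_0^{-1}\int_Yc_1(\mathcal H\otimes\Lambda^{-1})\wedge\Omega^m=\int_\Sigma f^*\omega+\frac{m\,H\cdot c_1(L)^{m-1}}{c_0}\int_\Sigma\beta.$$
By (5.5), property (1) holds when $\eta'$ is small enough.

**Step 5 (The lower bound).** Let $b\in N$. We work at $(z_0,b)$ with the frame chosen in Step 2. By (5.4), the $\Omega$-orthogonal complement of the fiber is spanned by a vector $\partial_z+\zeta$, where $\zeta$ is tangent to the fiber and $|\zeta|\le C|a|$.

The form $\operatorname{ev}^*\phi$ is semipositive. Expanding $\Omega^m$ with respect to this orthogonal splitting and discarding a nonnegative term, we get
$$\operatorname{ev}^*\phi\wedge\Omega^m\ge\big|d\operatorname{ev}(\partial_z+\zeta)\big|_\phi^2\;i\,dz\wedge d\bar z\wedge\omega_F^m.$$
Here $|\cdot|_\phi$ is the seminorm defined by $\phi$. Since $N$ is compact, $d\operatorname{ev}(\partial_z+\zeta)=b_*u_z+O(|a|)$. Therefore
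$$\big|d\operatorname{ev}(\partial_z+\zeta)\big|_\phi^2\ge|b_*u_z|^2_\phi-C|a||u_z|.$$

As $g(z_0)=1$ and $g_z(z_0)=0$, the derivative $du(z_0)$ is the complex linear part of $df(z_0)$. The antilinear part contributes nonpositively to $f^*b^*\phi$. Hence at $z_0$ we have
$$|b_*u_z|^2_\phi\;i\,dz\wedge d\bar z\ge f^*b^*\phi.$$

Outside $\Sigma\times N$, the integrand defining $\langle S,\phi\rangle$ is nonnegative. Integrating over $\Sigma\times N$ and applying the Cauchy–Schwarz inequality gives property (2). ∎

## 6. A Local Obstruction in Intermediate Bidimensions

In this section $2\le p\le n-2$, and $\omega$ is the Euclidean Kähler form on $\mathbb C^n$.

**Proposition 6.1.** *There is $T_0\in\mathcal P_p(\mathbb C^n)$ such that $T_0|_B\notin\mathcal C_p(B)$ for every ball $B$ centered at the origin.*

### 6.1. An Inequality for Analytic Cycles

Let $D\Subset B$ be balls in $\mathbb C^n$. Let $\varphi$ be a smooth real function and $b$ a smooth real 1-form on $B$. Let $\chi:B\to[0,1]$ be a smooth function with compact support in $D$, and suppose that $-K\omega\le dd^c\chi\le K\omega$. For a point $z$ and a complex $p$-plane $\xi$, define $h(z,\xi)$ by
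$$(dd^c\varphi-db)\wedge\omega^{p-1}\big|_\xi=h(z,\xi)\,\omega^p\big|_\xi.$$

For an effective $p$-cycle $W$ in $B$, let $\|\cdot\|_W$ be the $L^2$ norm over $\overline D$ for the mass measure of $W$. In this norm, forms are measured with the Euclidean metric of $\mathbb C^n$, and $h$ is evaluated on the tangent planes of $W$.

We will use the following identity, obtained by integrating by parts twice. It holds for any closed current $W$ of bidimension $(p,p)$ and any smooth real function $H$:
$$\langle W,\chi\,(dd^cH)^2\wedge\omega^{p-2}\rangle=-\langle W,dH\wedge d^cH\wedge dd^c\chi\wedge\omega^{p-2}\rangle.\tag{6.1}$$

**Lemma 6.2.** *There is a constant $C$, depending only on $p$, such that for every effective $p$-cycle $W$ in $B$ and every $s>0$,*
$$\langle W,\chi\,(dd^c\varphi)^2\wedge\omega^{p-2}\rangle\le C\big(K\|d\varphi\|_W\,M+(K+s)M^2\big),$$
*where $M^2=\|b\|_W^2+s^{-1}\|h\|_W^2$.*

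*Proof.* By the Cauchy–Schwarz inequality, it suffices to treat a reduced analytic set $W$. Over a neighborhood of $\overline D$, it has a resolution obtained by finitely many blowups. This resolution carries a Kähler form $\omega'$.

It suffices to prove the inequality on the resolution, with all quantities computed for the Kähler form $\omega+\varepsilon\omega'$. Indeed, the pointwise norms of $b$, $d\varphi$ and $h$ are bounded independently of $\varepsilon$, so we may then let $\varepsilon\to0$ by dominated convergence. We keep the notation $\omega$ for this Kähler form. All integrals are taken over the preimage $\widetilde D$ of $D$.

By the Lax–Milgram theorem, there is $v\in W_0^{1,2}(\widetilde D)$ with
$$dd^cv\wedge\omega^{p-1}-s\,v\,\omega^p=dd^c\varphi\wedge\omega^{p-1}=db\wedge\omega^{p-1}+h\,\omega^p.$$
This function is smooth in $\widetilde D$. Testing the equation against $v$ gives
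$$\|dv\|^2+s\|v\|^2\le CM^2.\tag{6.2}$$

If a real $(1,1)$-form $\alpha$ satisfies $\alpha\wedge\omega^{p-1}=\tau\omega^p$, then $\alpha^2\wedge\omega^{p-2}\le\tau^2\omega^p$. Apply this to $\alpha=dd^cH$, where $H=\varphi-v$ and $\tau=-sv$. We obtain
$$\int\chi\,(dd^cH)^2\wedge\omega^{p-2}\le s^2\|v\|^2\le CsM^2.$$
By (6.1), replacing $H$ by $\varphi$ changes the left hand side by at most $CK(\|d\varphi\|\,\|dv\|+\|dv\|^2)$. The lemma now follows from (6.2). ∎

### 6.2. A Geodesic Net

Let $\Gamma\subset S^3$ be an embedded finite graph whose edges $\gamma$ are geodesic arcs with weights $m_\gamma>0$. We call $\Gamma$ *balanced* if $\sum m_\gamma t_\gamma=0$ at every vertex. The sum is over the edges at that vertex, and $t_\gamma$ is the outgoing unit tangent vector.

**Lemma 6.3.** *There are a balanced graph $\Gamma\subset S^3$, a number $a\in(0,1)$ and a function $\psi\in C^\infty(S^3)$ with the following property. On each edge, parametrized by arclength, $\psi$ is a nonzero solution of $\psi''=-a^2\psi$.*

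*Proof.* Identify $\mathbb R^4$ with $\mathbb C^2$ for this proof, and let $\zeta=e^{2\pi i/5}$. For small $t>0$ and $j\in\mathbb Z/5$, put
$$P_j=\frac{(\zeta^j,t\zeta^{2j})}{\sqrt{1+t^2}},\qquad Q_j=\frac{(t\zeta^j,\zeta^{2j})}{\sqrt{1+t^2}}.$$
Let $\Gamma$ be the Petersen graph formed by the shortest arcs $P_jP_{j+1}$, $Q_jQ_{j+2}$ and $P_jQ_j$. Arcs of the first two kinds have a common length $\ell$, and those of the third kind have a common length $\ell'$. As $t\to0$, we have $\ell\to2\pi/5$ and $\ell'\to\pi/2$. For $t=0$ the graph consists of two great circles joined by five disjoint quarter circles. So it is embedded for small $t$.

Let $w=\sqrt5\,t/(1-t^2)$. Since $2\cos\frac{2\pi}5-2\cos\frac{4\pi}5=\sqrt5$, we have
$$P_{j-1}+P_{j+1}+wQ_j\in\mathbb RP_j,\qquad Q_{j-2}+Q_{j+2}+wP_j\in\mathbb RQ_j.$$
Hence $\Gamma$ is balanced if arcs of length $\ell$ have weight $m=\sin\ell$ and arcs of length $\ell'$ have weight $m'=w\sin\ell'$. At each vertex, the tangent of $P_jQ_j$ is nearly orthogonal to the other two tangents. Since $m'>0$, the three tangents are pairwise independent.

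As $m'/m\to0$, for small $t$ there is $a\in(0,1)$ with
$$\tan(a\ell/2)\tan(a\ell'/2)=m'/(2m).\tag{6.3}$$
Parametrize each arc by arclength $\theta$ from its midpoint, orienting $P_jQ_j$ from $P_j$ to $Q_j$. On the three kinds of arcs, define $\psi$ respectively by
$$\frac{\cos a\theta}{\cos(a\ell/2)},\qquad-\frac{\cos a\theta}{\cos(a\ell/2)},\qquad-\frac{\sin a\theta}{\sin(a\ell'/2)}.$$
Then $\psi(P_j)=1$ and $\psi(Q_j)=-1$. By (6.3), the weighted sum of the outgoing derivatives of $\psi$ vanishes at every vertex.

It remains to extend $\psi$ smoothly to $S^3$. By a partition of unity, it is enough to do this near a vertex. Choose linear coordinates $(s_1,s_2,s_3)$ in an exponential chart so that the three vectors $m_\gamma t_\gamma$ are $(1,0,0)$, $(0,1,0)$ and $(-1,-1,0)$. Let $\psi_1,\psi_2,\psi_3$ be the restrictions of $\psi$ to the rays with these velocities, continued analytically past $0$. They have a common value $\psi_0$ at $0$, and $\sum\psi_i'(0)=0$. Therefore
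$$k(s)=\frac{\psi_3(-s)-\psi_1(s)-\psi_2(s)+\psi_0}{s^2}$$
is smooth. The function $\psi_1(s_1)+\psi_2(s_2)-\psi_0+s_1s_2\,k(s_1)$ is the required extension. ∎

### 6.3. Proof of Proposition 6.1

Write points of $\mathbb C^n=\mathbb C^4\times\mathbb C^{p-2}\times\mathbb C^{n-p-2}$ as $(x,y)$. Here $x\in\mathbb R^4$ is the real part of the first factor, and $y\in\mathbb R^d$, with $d=2n-4$, collects the other real coordinates.

For an edge $\gamma$, let $C_\gamma\subset\mathbb R^4$ be the cone over $\gamma$ and $E_\gamma$ the plane it spans. Let $\xi_\gamma$ denote both the complex $p$-plane $(E_\gamma\otimes\mathbb C)\times\mathbb C^{p-2}\times\{0\}$ and its unit $2p$-vector. Using Lebesgue measure, define
$$\langle T_0,\phi\rangle=\sum_\gamma m_\gamma\int_{C_\gamma\times\mathbb R^d}\phi(\xi_\gamma).$$
This current is strongly positive.

Apply the divergence theorem to each summand. The boundary term over the ray through a vertex $P$ is given, up to a fixed sign, by the multivector $m_\gamma\,P\wedge JP\wedge Jt_\gamma\wedge\xi'$, where $\xi'$ orients $\mathbb C^{p-2}$. These terms cancel because $\Gamma$ is balanced. So $T_0$ is closed.

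Dilations multiply $T_0$ by constants. Thus, if the proposition fails for $T_0$ on one ball, it fails on all balls centered at the origin. We assume this and derive a contradiction.

**The test data.** Let $r=|x|$, and extend $\psi$ to $\mathbb R^4\setminus\{0\}$ as a homogeneous function of degree zero. Choose a smooth function $\kappa(r)$ which vanishes for $r\le1$ and equals $r^a$ for $r\ge2$. Then
$$\kappa_1=\kappa''+\kappa'/r-a^2\kappa/r^2$$
is supported in $[1,2]$. Put
$$\varphi=\kappa(r)\,\psi,\qquad b=-a^{-2}r^2\kappa_1(r)\,d^c\psi.$$
On each planar sector $C_\gamma$, the intrinsic operators satisfy
$$\Delta\varphi=\kappa_1\psi=\operatorname{div}\big(-a^{-2}r^2\kappa_1\nabla\psi\big).$$
This says that $h(z,\xi_\gamma)=0$ for $z\in C_\gamma\times\mathbb R^d$.

Fix a smooth function $\chi_0:[0,\infty)\to[0,1]$ which equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. For $R\ge2$, let $\chi=\chi_0(r/R)\,\chi_0(|y|/R)$. Let $D$ and $B$ be the balls of radii $3R$ and $4R$. We may take $K=O(R^{-2})$.

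**Passing to the limit.** Let $W_k$ be effective cycles converging to $T_0$ on $B$. Their mass measures and tangent planes define measures on the product of $B$ with the Grassmannian of complex $p$-planes.

Any weak limit of these measures projects to the mass measure of $T_0$, as one sees by testing against multiples of $\omega^p$. Over almost every point of $C_\gamma\times\mathbb R^d$, the limit gives a probability measure on unit $2p$-vectors whose barycenter is the unit vector $\xi_\gamma$. By strict convexity of the Euclidean norm, it is the Dirac mass at $\xi_\gamma$. Hence $\|h\|_{W_k}\to0$.

Apply Lemma 6.2 to $W_k$. Let $k\to\infty$, and then let $s\to0$. For the mass measure of $T_0$ on $\overline D$, we have $\|d\varphi\|^2=O(R^{d+2a})$ and $\|b\|^2=O(R^d)$. We conclude that
$$\langle T_0,\chi\,(dd^c\varphi)^2\wedge\omega^{p-2}\rangle\le CR^{d+a-2},\tag{6.4}$$
with $C$ independent of $R$.

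**The contradiction.** The left hand side of (6.4) is a fixed positive multiple of $R^dI(R)$, where
$$I(R)=\sum_\gamma m_\gamma\int_{C_\gamma}\chi_0(r/R)\,\det\nabla^2(\varphi|_{C_\gamma}).$$
By (6.1), $I(R)=O(R^{2a-2})$. This tends to zero because $a<1$.

For $r\ge2$, the function $\varphi|_{C_\gamma}$ has the form $\rho_\gamma r^a\cos(a\theta+\theta_\gamma)$ with $\rho_\gamma\neq0$. Its Hessian determinant is
$$-\rho_\gamma^2\,a^2(1-a)^2\,r^{2a-4},$$
which is integrable at infinity. So the weighted integral of the determinant without the cutoff equals $\lim_{R\to\infty} I(R)=0$. Subtracting this integral from $I(R)$, we find
$$I(R)=\sum_\gamma m_\gamma\,\rho_\gamma^2\,a^2(1-a)^2\int_{C_\gamma}\big(1-\chi_0(r/R)\big)\,r^{2a-4}=c\,R^{2a-2},$$
where $c>0$. Since $a>0$, this contradicts (6.4) for large $R$. ∎

## 7. Completion of the Proofs

The following lemma allows us to pass between local and global statements. Let $B$ be the unit ball in $\mathbb C^n$.

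**Lemma 7.1.** *Let $(X,\omega)$ be a Kähler manifold of dimension $n$, and let $T$ be a smooth strongly positive closed $(q,q)$-form on $\mathbb C^n$, with $q\ge1$. There are a holomorphic open embedding $\iota:B\to X$ and a smooth strongly positive closed form $\widehat T$ on $X$ such that $\iota^*\widehat T=T$ and $[\widehat T]=c[\omega^q]$ for some $c>0$. For $X=\mathbb P^n$ with the Fubini–Study form, $\iota$ may be taken linear.*

*Proof.* Choose a relatively compact coordinate ball on which $\omega=dd^c\rho$ and $\rho$ is comparable to $|z|^2$. On $\mathbb P^n$, use affine coordinates. For small $\varepsilon>0$, let $\kappa$ be a smooth convex function which is constant on $(-\infty,\varepsilon]$ and equals the identity on $[3\varepsilon,\infty)$.

The form $dd^c\kappa(\rho)$ extends by $\omega$ to a semipositive form $\omega_1$ on $X$, cohomologous to $\omega$. Rescale the coordinates so that $B\subset\{\rho<\varepsilon\}$. Then $\omega_1$ vanishes on $B$.

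Write $T=dd^cU$ with $U$ smooth and real. Let $\chi$ be a cutoff function, compactly supported in the chart, which equals $1$ near $\{\rho\le3\varepsilon\}$. Put
$$\widehat T=dd^c(\chi U)+c\,\omega_1^q.$$
The first term is strongly positive outside the support of $d\chi$. On that compact set, $\omega_1^q=\omega^q$ lies in the interior of the strongly positive cone. So $\widehat T$ has the required properties for large $c$. ∎

*Proof of Theorem 3.* Mollifications of the current $T_0$ of Proposition 6.1 are smooth strongly positive closed forms converging to $T_0$. Since $\mathcal C_p(B)$ is closed, one of them, say $T$, satisfies $T|_B\notin\mathcal C_p(B)$.

Apply Lemma 7.1 to $T$ with $q=n-p$. Pullback by $\iota$ maps $\mathcal C_p(X)$ into $\mathcal C_p(B)$. Hence $c^{-1}\widehat T$ is the required form. ∎

*Proof of Theorem 1.* The cases $p=0$ and $p=n$ are elementary, and the case $p=n-1$ is proved in [De]. For $2\le p\le n-2$, equality fails by Theorem 3. For $p=1$ and $X$ rational homogeneous, equality is Theorem 2.

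It remains to treat $T\in\mathcal P_1(\mathbb C^n)$ with $n\ge2$. By mollification we may assume that $T$ is smooth. By Lemma 7.1 and a dilation, the restriction of $T$ to any given ball extends to a positive closed form on $\mathbb P^n$. By Theorem 2, $T$ is therefore a limit, on that ball, of positive linear combinations of algebraic curves of $\mathbb C^n$. Every test form is supported in some ball, so $T\in\mathcal C_1(\mathbb C^n)$. ∎

## References

[AB] K. Adiprasito and F. Babaee, *Convexity of complements of tropical varieties, and approximations of currents*, Math. Ann. 373 (2019).

[BH] F. Babaee and J. Huh, *A tropical approach to a generalized Hodge conjecture for positive currents*, Duke Math. J. 166 (2017).

[CGS] K. Cieliebak, A. R. Gaio and D. Salamon, *J-holomorphic curves, moment maps, and invariants of Hamiltonian group actions*, Int. Math. Res. Not. (2000).

[CM] D. Coman and G. Marinescu, *On the approximation of positive closed currents on compact Kähler manifolds*, Math. Rep. (Bucur.) 15 (2013).

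[DF] A. Daemi and K. Fukaya, *Monotone Lagrangian Floer theory in smooth divisor complements: II*, arXiv:1809.03409.

[De] J.-P. Demailly, *Courants positifs extrêmaux et conjecture de Hodge*, Invent. Math. 69 (1982).

[Fe] H. Federer, *Geometric Measure Theory*, Springer, 1969.

[Ko] J. Kollár, *Lectures on Resolution of Singularities*, Princeton University Press, 2007.

[KM] J.-L. Koszul and B. Malgrange, *Sur certaines structures fibrées complexes*, Arch. Math. 9 (1958).

[La] A. Lagerberg, *Super currents and tropical geometry*, Math. Z. 270 (2012).

[Li] P. Li, *On the structure of complete Kähler manifolds with nonnegative curvature near infinity*, Invent. Math. 99 (1990).

[Mi] Y. Miyaoka, *The Chern classes and Kodaira dimension of a minimal variety*, Adv. Stud. Pure Math. 10 (1987).

[MFK] D. Mumford, J. Fogarty and F. Kirwan, *Geometric Invariant Theory*, third edition, Springer, 1994.

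[Ti] G. Tian, *On a set of polarized Kähler metrics on algebraic manifolds*, J. Differential Geom. 32 (1990).

[Ya] S.-T. Yau, *On the Ricci curvature of a compact Kähler manifold and the complex Monge–Ampère equation, I*, Comm. Pure Appl. Math. 31 (1978).
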